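\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator\length{length}
\DeclareMathOperator\area{area}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\Orb}{{\mathcal O}}
\newcommand{\MLS}{{\rm MLS}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Anosov Reeb flows and Finsler surfaces]{Anosov Reeb flows on unit tangent bundles of surfaces are Finsler geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C60, 37D20; Secondary 53D25, 53C65}
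\keywords{Marked length spectrum, Anosov flow, Reeb flow, Finsler metric, thermostat, geodesic current}

\begin{abstract}
We determine which functions are marked length spectra of Finsler metrics with Anosov geodesic flow on a closed surface of genus at least two.
The only obstruction is the obvious one: every Anosov Reeb flow on the unit tangent bundle is smoothly conjugate to the geodesic flow of a smooth Finsler metric, which can be chosen reversible when the periods are symmetric.
The same construction shows that every Anosov flow on the unit tangent bundle is smoothly orbit equivalent to a thermostat of negative curvature, and that every geodesic current with a continuous positive product density gives the marked length spectrum of a continuous Finsler metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface of genus at least two, with a fixed hyperbolic metric and unit tangent bundle~$UM$.
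Flows, forms and metrics are~$C^\infty$ unless we say otherwise, and Finsler metrics need not be reversible.
The \emph{marked length spectrum}~$\MLS_F$ of a Finsler metric~$F$ assigns to each nontrivial oriented free homotopy class the least length of its representatives.
As with any inverse problem, there are two questions.
What does the spectrum determine, and which functions are spectra?

\medskip

Much is known about the first question.
The spectrum determines a Riemannian metric of negative curvature, by Otal~\cite{Otal} and Croke~\cite{Cro}, and more generally a Riemannian metric with Anosov geodesic flow, by Guillarmou, Lefeuvre and Paternain~\cite{GLP}.
A Finsler metric with Anosov geodesic flow has many isospectral deformations~\cite[\S14]{CS}, but its spectrum still determines its geodesic flow up to smooth conjugacy~\cite{FO,GRH}.
Extending a theorem of Croke and Dairbekov~\cite{CD}, Cossarini and Sabourau~\cite{CS} recently proved that a reversible metric of this kind has the least Holmes--Thompson area among the reversible Finsler metrics whose spectrum dominates its own.

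\medskip

This article is about the second question.
Boundary distance functions of Finsler discs were constructed by Arcostanzo~\cite{Arc}, and Burago and Ivanov~\cite{BI} realized all small symplectic perturbations of the lens map of a simple Finsler metric.
On a closed surface, a contact form close enough to a Finsler contact form is again Finsler, by Gray stability.
We know of no global result.

There is a necessary condition, since a Finsler geodesic flow is the Reeb flow of a contact form.
To compare periods with lengths, we use the following theorem of Ghys; see~\cite[\S3]{CS} for the reason why no finite cover appears.

\begin{theorem}[\cite{Ghy}] \label{theo:ghys}
For every Anosov flow~$\psi$ on a manifold~$Y$ diffeomorphic to~$UM$, there is a homeomorphism $h:Y \to UM$ taking the oriented orbits of~$\psi$ to those of the hyperbolic geodesic flow.
\end{theorem}

We call~$h$ a \emph{marking}.
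The \emph{period function}~$\ell_\psi$ of a marked flow assigns to a class~$c$ the period of the orbit sent by~$h$ to the closed geodesic in~$c$.
It is \emph{symmetric} if $\ell_\psi(c^{-1})=\ell_\psi(c)$ for every~$c$.
Our main result is that the necessary condition is sufficient.

\begin{theorem} \label{theo:main}
Let $\alpha$ be a contact form on a manifold~$Y$ diffeomorphic to~$UM$, whose Reeb flow~$\psi$ is Anosov and marked.
Then there are a Finsler metric~$F$ on~$M$ and a diffeomorphism from its unit cotangent bundle to~$Y$ which pulls~$\alpha$ back to the tautological form.
In particular, $\psi$ is smoothly conjugate to the geodesic flow of~$F$.
Moreover,
\[
\MLS_F = \ell_\psi.
\]
If $\ell_\psi$ is symmetric, then $F$ can be chosen reversible, with geodesics of arbitrarily small hyperbolic geodesic curvature.
\end{theorem}

The Anosov assumption cannot be dropped.
Reeb flows of unit volume on~$UM$ can have arbitrarily small entropy, while Finsler geodesic flows on~$M$ cannot~\cite{AASS}.
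Together with the results recalled above, Theorem~\ref{theo:main} gives the following description of the set of spectra.

\begin{corollary} \label{coro:main}
The period function is a bijection from the marked Anosov Reeb flows on~$UM$, up to smooth conjugacy respecting the markings of the orbits, onto the marked length spectra of Finsler metrics on~$M$ with Anosov geodesic flow.
If $\ell_\psi$ is symmetric, then
\[
\frac{1}{2\pi} \int_Y |\alpha \wedge d\alpha| = \min \{ \area(F) \mid F \text{ reversible, } \MLS_F \geq \ell_\psi \}.
\]
\end{corollary}

Part of the proof does not use the contact form.
Denote by~$X$, $H$ and~$V$ the geodesic, horizontal and vertical vector fields on~$UM$.
For a function~$\kappa$ on~$UM$, the flow of $X+\kappa V$ is called a \emph{thermostat}.
Its orbits project to the curves with geodesic curvature~$\kappa$, and its \emph{curvature} is the function $\mathbb{K}=-1-H\kappa+\kappa^2$; see~\cite{DP}.
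Special families of Anosov flows, notably the quasi-Fuchsian flows, are known to be thermostats for suitable metrics~\cite{MP,CP}.
In fact, they all are.

\begin{theorem} \label{theo:thermostat}
Let $\eps>0$.
Every Anosov flow on~$UM$ is smoothly orbit equivalent to a thermostat $X+\kappa V$ with $|\kappa|<\eps$ and $\mathbb{K}<0$.
In particular, it is joined by a path of Anosov flows to the image of the hyperbolic geodesic flow under a diffeomorphism.
\end{theorem}

The construction also has a version in low regularity, which involves no flow.
Write $M=\Gamma \backslash \Hy$ and let $\partial$ be the circle at infinity.
A \emph{geodesic current}~$\mu$ is a Radon measure on the pairs of distinct points of~$\partial$, invariant under~$\Gamma$ and under the flip.
We denote by $i(\mu,\cdot)$ its intersection number with closed curves~\cite{Bon}.
The functions arising in this way are studied by Mart\'inez-Granado and Thurston in~\cite{MGT}.

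\begin{theorem} \label{theo:current}
Let $\mu=G \, \nu \otimes \nu$ be a geodesic current, where $\nu$ is a finite measure on~$\partial$ with full support and no atoms, and $G$ is continuous and positive off the diagonal.
Then there is a continuous reversible Finsler metric~$F$ on~$M$ such that $\MLS_F = i(\mu,\cdot)$.
\end{theorem}

This applies to the Gibbs current of every flip-invariant H\"older potential on~$UM$; see~\cite{Led}.

\medskip

All these are existence results on surfaces.
They do not settle the question of~\cite[\S15]{CS} about metrics without conjugate points, and they do not single out the Riemannian spectra.

\medskip

Section~\ref{sec:outline} sketches the argument, and Section~\ref{sec:anosov} collects what we need about Anosov flows.
Section~\ref{sec:visual} contains the main estimate, which concerns a single action on the circle.
In Section~\ref{sec:lines}, we use it to draw the orbits of a flow as lines in~$\Hy$, and we prove Theorem~\ref{theo:thermostat}.
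The lines are adjusted to the contact form in Section~\ref{sec:balanced}, and the main theorem follows in Section~\ref{sec:proof}.
Theorem~\ref{theo:current} is proved in Section~\ref{sec:current}.
Two open questions are stated in Section~\ref{sec:open}.

\section{Outline of the proof of the main theorem} \label{sec:outline}

Suppose first that $\ell_\psi$ is symmetric.
The form~$d\alpha$ induces a measure on the space of lifted orbits, which the marking identifies with the space of geodesics of~$\Hy$.
Following Busemann's approach to Hilbert's fourth problem, one can define the length of a curve by counting the geodesics that cross it.
This Crofton length has the right spectrum.
However, the marking is not smooth, so there is no reason for this length to come from a Finsler metric, and smoothing it changes the spectrum.

We keep the measure and move the geodesics instead.
We look for lines~$L_\gamma \subseteq \Hy$, depending smoothly and equivariantly on the lifted orbit~$\gamma$, with exactly one line tangent to each unit vector.
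The passage from such a family and an area form to a Finsler metric is classical; see~\cite{APB}.
The difficulty is to find the family.

\medskip

The first ingredient is a new notion of visual angle.
The flow endows~$\partial$ with two $C^1$ structures, one for each end of the orbits.
Both can be singular with respect to the hyperbolic structure.
For each of them, we build a visual measure at every point $x \in \Hy$ by averaging bump measures attached to the points far from~$x$.
This is modelled on Patterson's construction~\cite{Pat}.
The new measure is weakly close to the hyperbolic one.
Its density is very irregular in~$\xi \in \partial$, but it increases at a definite rate when $x$ moves towards~$\xi$.
The line~$L_\gamma$ consists of the points from which the two ends of~$\gamma$ are seen in opposite directions.
The growth of the densities is exactly what makes the direction of~$L_\gamma$ turn monotonically as $\gamma$ runs through the lines passing through a point.

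\medskip

The second ingredient is needed when $\ell_\psi$ is not symmetric.
The lines through a point form a loop in the orbit space.
This loop must lift to a closed Legendrian curve, which will be a unit cotangent circle.
We achieve this by pushing all the lines sideways by a distance~$r(x)$.
The closing condition determines~$r$ and forces $|\nabla r|<1$, so the turning property survives.
We then obtain a convex body in each cotangent plane, and a translation by an exact form brings the origin inside.

\section{Anosov flows and their orbit spaces} \label{sec:anosov}

This section fixes notation and extracts from an Anosov flow the two actions on the circle used later.

\medskip

Distances, gradients and curvatures always refer to the hyperbolic metric, and $\nabla$ always acts on the variable $x \in \Hy$.
We orient~$\partial$ counterclockwise.
Let $v_x(\xi)$ be the unit vector at~$x$ pointing to $\xi \in \partial$, and let $x_t$ be the point at distance~$t$ from~$x$ in this direction.
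Let $\angle_x(\zeta,\xi) \in [0,2\pi)$ be the counterclockwise angle from~$v_x(\zeta)$ to~$v_x(\xi)$.
Each derivative of this angle in~$x$ is bounded independently of $x$, $\zeta$ and~$\xi$.

A \emph{Finsler metric} is a function on~$TM$ which is the support function of a smooth family of convex bodies $B_x \subseteq T_x^*M$, with positively curved boundaries and with the origin in their interiors.
The union of the curves~$\partial B_x$ is the unit cotangent bundle.
The geodesic flow is the Reeb flow of the tautological form on it, and the Holmes--Thompson area is the contact volume divided by~$2\pi$.

\medskip

Let $(Y,\psi,h)$ be a marked Anosov flow.
Lift~$h$ to a $\Gamma$-equivariant homeomorphism $\tilde Y \to U\Hy$.
Each lifted orbit then has a forward endpoint~$\xi$ and a backward endpoint~$\eta$ in~$\partial$.
The fibers of~$\xi$ and~$\eta$ are the weak stable and weak unstable leaves.
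The flow on~$\tilde Y$ is free and proper, so its \emph{orbit space}~$\Orb$ is a smooth surface and $\tilde Y \to \Orb$ is a principal $\R$-bundle.
By compactness of~$Y$, if $h$ sends an orbit segment of duration $t \geq 0$ to a geodesic segment of length~$s$, then
\begin{equation} \label{eq:time}
C^{-1} s - C \leq t \leq Cs+C.
\end{equation}

We will use two known results.

\begin{theorem} \label{theo:known}
\mbox{ }
\begin{enumerate}
\item The weak stable and weak unstable foliations of an Anosov flow on a closed $3$-manifold are of class~$C^1$. \label{known1}
\item Two marked Anosov Reeb flows with the same period function are conjugate by a diffeomorphism which matches their contact forms. This diffeomorphism has a $\Gamma$-equivariant lift preserving the endpoints of the orbits. \label{known2}
\end{enumerate}
\end{theorem}

For~\eqref{known1}, see~\cite{Has}.
In~\eqref{known2}, Liv\v{s}ic theory turns the orbit equivalence given by the markings into a conjugacy, by sliding along the orbits~\cite[\S19.2]{KH}.
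This conjugacy is smooth by~\cite{FO,GRH}.
It matches the contact forms because their kernels are the sums of the strong stable and strong unstable bundles.

\medskip

By Theorem~\ref{theo:known}.\eqref{known1}, the circle~$\partial$ has two $\Gamma$-invariant $C^1$ structures $\partial^+$ and~$\partial^-$ such that
\[
(\xi,\eta) : \Orb \to (\partial^+ \times \partial^-) \setminus \{\xi=\eta\}
\]
is a $C^1$ diffeomorphism.
We also view $\gamma=(\xi,\eta) \in \Orb$ as the hyperbolic geodesic from~$\eta$ to~$\xi$, and we write $\bar\gamma=(\eta,\xi)$.

\begin{definition}
A $\Gamma$-invariant $C^1$ structure on~$\partial$ is \emph{expanding} if there are positive length elements $\beta(x,\cdot)$ on~$\partial$, with $\beta(x,\xi)$ continuous in $(x,\xi)$ and $\Gamma$-equivariant, and constants $0<a\leq 1$, $b \geq a$ and~$C$ such that
\begin{equation} \label{eq:expanding}
C^{-1} e^{at} \leq \frac{\beta(x_t,\xi)}{\beta(x,\xi)} \leq C e^{bt} \qquad \text{for all } t \geq 0.
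\end{equation}
\end{definition}

By cocompactness, $\beta(x,\xi)/\beta(y,\xi)$ is bounded in terms of~$d(x,y)$.

\begin{lemma} \label{lem:expanding}
The structures $\partial^+$ and~$\partial^-$ of a marked Anosov flow are expanding.
\end{lemma}

\begin{proof}
At the point $h^{-1}(v_x(\xi))$, the differential of the endpoint map identifies the strong unstable line with~$T_\xi \partial^+$.
Let $\beta(x,\xi)$ be the norm induced by a Riemannian metric on~$Y$.
The endpoint map is invariant under the flow, so \eqref{eq:expanding} follows from the Anosov property and~\eqref{eq:time}.
For~$\partial^-$, reverse the flow.
\end{proof}

\section{Visual measures} \label{sec:visual}

We now construct visual measures adapted to an expanding structure.
They depend on a large parameter~$R$.
Constants~$C$ are independent of~$R$, and $o(1)$ denotes a quantity tending to zero uniformly as $R \to \infty$.

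\begin{proposition} \label{prop:visual}
Fix an expanding structure on~$\partial$.
For large~$R$, there are a $\Gamma$-equivariant positive length element $m(x,\xi)$ and a $\Gamma$-invariant function $e(x,\xi)$, smooth in~$x$ with all derivatives continuous in~$(x,\xi)$, with the following properties, where $v=v_x(\xi)$.
\begin{enumerate}
\item $\angle_x(\xi,\xi') + e(x,\xi') - e(x,\xi) = \int_\xi^{\xi'} m(x,\cdot)$ for every arc from~$\xi$ to~$\xi'$. \label{v1}
\item $\nabla^j e = o(1)$ for every $j \geq 0$. \label{v2}
\item $\nabla m = (\Lambda v + o(1)) \, m$, where $a/2 \leq \Lambda(x,\xi) \leq b+2$. \label{v3}
\item $|\nabla^2 m| \leq C m$ and $\nabla^2 m(v,v) \geq (a^2/8 - o(1)) \, m$. \label{v4}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an even smooth function $\chi \geq 0$ supported in $[-1,1]$ and equal to~$1$ on $[-\frac12,\frac12]$.
For a unit vector~$w$ at~$y$, let $\phi \in (-\pi,\pi]$ be the angle from~$w$ to~$v_y(\xi)$, and define
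\[
\beta_w(\xi) = \frac{\chi(\phi) \, \beta(y,\xi)}{N(w)},
\]
where $N(w)$ is chosen so that $\beta_w$ is a probability measure.
By cocompactness, $N$ lies between two positive constants.
For fixed~$y$, the density~$\beta_w$ is smooth in~$w$.
Each of its derivatives is supported in $\{|\phi| \leq 1\}$ and bounded by a constant times~$\beta(y,\xi)$.

Next, fix a smooth nondecreasing function~$k_1$ on~$\R$, equal to~$a/2$ on $(-\infty,0]$ and to~$b+2$ near~$+\infty$, with $k_1' \leq a^2/8$.
Set $k(t)=\int_0^t k_1(s-R) \, ds$.
Then
\begin{equation} \label{eq:k}
a/2 \leq k' \leq b+2 \qquad \text{and} \qquad (k')^2-k'' \geq a^2/8.
\end{equation}
Let $K=\chi_0 \, e^{-k}$, where $\chi_0$ is a fixed smooth cutoff equal to~$0$ on $[0,1]$ and to~$1$ on $[2,\infty)$.
Write $d=d(x,y)$, and let $w(x,y)$ be the unit vector at~$y$ pointing away from~$x$.
We define
\begin{equation} \label{eq:m}
m(x,\xi) = c_R \int_\Hy K(d) \, \beta_{w(x,y)}(\xi) \, dy,
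\end{equation}
where $c_R \int_\Hy K(d) \, dy = 2\pi$.
Thus $m(x,\cdot)$ has mass~$2\pi$.

\medskip

\emph{Size of~$m$.}
Fix $x$ and~$\xi$.
The angle~$\vartheta$ at~$x$ between $y$ and~$\xi$ satisfies
\begin{equation} \label{eq:tan}
\tan(\vartheta/2) = e^{-d} \tan(|\phi|/2).
\end{equation}
Hence, on the circle of radius $t \geq 1$ about~$x$, the sets $\{|\phi| \leq 1\}$ and $\{|\phi| \leq \frac12\}$ are arcs centered at~$x_t$ whose lengths lie between two positive constants.
On these arcs, $\beta(y,\xi)$ is comparable to $\beta(x_t,\xi)$.

Let $f(t)=e^{-k(t)} \beta(x_t,\xi)$.
By~\eqref{eq:expanding} and the choice of~$k$,
\[
f(t) \leq C e^{-a(R-t)/2} f(R) \quad (t \leq R), \qquad f(t) \leq C e^{-(t-R)} f(R) \quad (t \geq R),
\]
and $f$ is comparable to~$f(R)$ on $[R-1,R]$.
It follows that $m(x,\xi)$ is comparable to $c_R f(R)$, and that
\begin{equation} \label{eq:error}
c_R \int_{\{d \geq 1, \, |\phi| \leq 1\}} e^{-d} \, e^{-k(d)} \beta(y,\xi) \, dy \leq C e^{-aR/2} \, m(x,\xi).
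\end{equation}

\emph{Derivatives of~$m$.}
For $d \geq 1$, the derivatives of~$d$ in~$x$ are bounded, and those of~$w(x,y)$ are~$O(e^{-d})$.
The bounds on~$f$ therefore allow us to differentiate~\eqref{eq:m} under the integral sign any number of times, and they give $|\nabla^j m| \leq C_j \, m$.

The terms in which a derivative falls on~$\beta_w$ or on~$\chi_0$ carry a factor~$O(e^{-d})$.
By~\eqref{eq:error}, they contribute $o(1) \, m$.
In the remaining terms, \eqref{eq:tan} gives $\nabla d=-v+O(e^{-d})$ and $\nabla^2 d(v,v)=O(e^{-d})$.
Thus
\begin{align*}
\nabla m &= \Big( c_R \int k' K \beta_w \, dy \Big) v + o(1) \, m, \\
\nabla^2 m(v,v) &= c_R \int \big( (k')^2-k'' \big) K \beta_w \, dy + o(1) \, m.
\end{align*}
Now \eqref{v3} and~\eqref{v4} follow from~\eqref{eq:k}.

\medskip

\emph{The function~$e$.}
Define
\[
e(x,\xi) = \int_{\zeta \in \partial} \Big( \frac12 - \frac{\angle_x(\zeta,\xi)}{2\pi} \Big) \, m(x,\zeta).
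\]
As $\xi$ moves counterclockwise, the bracket decreases at the rate $1/2\pi$ per unit of visual angle, and it jumps by~$1$ when $\xi$ passes~$\zeta$.
Since $m(x,\cdot)$ has mass~$2\pi$, this gives~\eqref{v1}.

Choose~$y$ at random with density proportional to~$K(d)$, then choose~$\zeta$ with law~$\beta_{w(x,y)}$.
The law of~$\zeta$ is $m(x,\cdot)/2\pi$.
The direction of~$y$ seen from~$x$ is uniformly distributed, and it differs from~$v_x(\zeta)$ by~$O(e^{-d})$, by~\eqref{eq:tan}.
The law of~$d$ is proportional to $K(t) \sinh t \, dt$, so $d \geq R/2$ with probability $1-o(1)$.
The bracket has zero mean for the uniform distribution.
Therefore $e=o(1)$.
Finally, each derivative~$\nabla^j e$ is bounded independently of~$R$, because $|\nabla^j m| \leq C_j m$.
Interpolation on unit balls of~$\Hy$ gives~\eqref{v2}.
\end{proof}

\section{Line systems} \label{sec:lines}

In this section, $\partial^+$ and~$\partial^-$ are two expanding structures, and $\Orb$ is the complement of the diagonal in $\partial^+ \times \partial^-$.
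Subscripts $\xi$ and~$\eta$ denote partial derivatives in counterclockwise $C^1$ coordinates.

\begin{definition} \label{def:line}
Let $I \subseteq \Orb \times \Hy$ be a closed set, which is the zero set of a $\Gamma$-invariant function~$\rho$ defined near~$I$.
Assume that $\rho$ and~$\nabla \rho$ are~$C^1$ and that $\nabla \rho \neq 0$.
The sets
\[
L_\gamma = \{ x \mid (\gamma,x) \in I \} \qquad \text{and} \qquad C_x = \{ \gamma \mid (\gamma,x) \in I \}
\]
are the \emph{lines} and the \emph{pencils} of~$I$.
We call~$I$ a \emph{line system} if the following conditions hold.
\begin{enumerate}
\item[(L1)] Each $L_\gamma$ is an embedded curve which, parametrized by arclength, is a quasi-geodesic from~$\eta$ to~$\xi$ with constants independent of~$\gamma$. We denote its unit tangent vector by~$T$.
\item[(L2)] We have $\rho_\xi>0>\rho_\eta$ on~$I$, and the \emph{slope} $|\rho_\xi/\rho_\eta|$ has positive derivative along each line.
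\item[(L3)] The map $T:I \to U\Hy$ is a $C^1$ diffeomorphism.
\end{enumerate}
The system is \emph{symmetric} if $\partial^+=\partial^-$ and $\rho(\bar\gamma,x)=-\rho(\gamma,x)$.
When $\Orb$ is the orbit space of an Anosov flow, the system is \emph{smooth} if $\rho$ is smooth.
\end{definition}

By~(L3), the pencils are circles and $I/\Gamma$ is compact.

\begin{lemma} \label{lem:two}
In a line system, for any two distinct points $y$ and~$x$, exactly one line passes through~$y$ and then through~$x$.
This line is a $C^1$ function of~$(y,x)$, and the length of its arc from~$y$ to~$x$ tends to zero as $x \to y$.
\end{lemma}

\begin{proof}
The pairs $(\gamma,x) \in I$ such that $\gamma \in C_y$ and $x$ comes after~$y$ on~$L_\gamma$ form an annulus $C_y \times (0,\infty)$, where the second coordinate is arclength.
Consider its projection to $\Hy \setminus \{y\}$.
A vector in the kernel of the differential is tangent at~$\gamma$ to both $C_y$ and~$C_x$.
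These curves have different slopes by~(L2), so the vector is zero.
The projection is thus a local diffeomorphism.

It is proper by~(L1) and the compactness of~$C_y$, so it is a covering.
By~(L3), the image of $C_y \times \{t\}$ winds once around~$y$ for small~$t$.
Hence the covering has one sheet.
The dependence on~$(y,x)$ follows from the implicit function theorem applied to $\rho(\gamma,y)=\rho(\gamma,x)=0$.
\end{proof}

Along a line, define the positive functions
\[
j^+ = \frac{\rho_\xi}{|\nabla \rho|} \qquad \text{and} \qquad j^- = -\frac{\rho_\eta}{|\nabla \rho|}.
\]
Up to sign, they are the normal velocities of~$L_\gamma$ when $\xi$ or~$\eta$ varies.
Primes denote derivatives with respect to arclength.

\begin{proposition} \label{prop:lines}
For every $\eps>0$, there is a line system whose lines have geodesic curvature less than~$\eps$ in absolute value, and such that
\begin{equation} \label{eq:convex}
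(j^+)'>0, \qquad (j^-)'<0, \qquad (j^+)''>0, \qquad (j^-)''>0.
\end{equation}
It can be chosen symmetric if $\partial^+=\partial^-$.
If $\Orb$ is the orbit space of an Anosov flow, it can be chosen smooth, and both smooth and symmetric if the flip $\gamma \mapsto \bar\gamma$ is smooth.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:visual} to $\partial^+$ and~$\partial^-$, with the same large~$R$, and set
\[
\rho_0(\gamma,x) = \angle_x(\eta,\xi)-\pi, \qquad \rho(\gamma,x) = \rho_0(\gamma,x) + e^+(x,\xi) - e^-(x,\eta).
\]
By Proposition~\ref{prop:visual}.\eqref{v1},
\begin{equation} \label{eq:rho}
\rho_\xi = m^+(x,\xi) \qquad \text{and} \qquad \rho_\eta=-m^-(x,\eta).
\end{equation}
In particular, $\rho$ and all its derivatives in~$x$ are~$C^1$ on $\Orb \times \Hy$.
If $\partial^+=\partial^-$, we take $e^+=e^-$, and then $\rho(\bar\gamma,x)=-\rho(\gamma,x)$.

The function~$\rho_0$ depends only on the signed distance from~$x$ to the geodesic~$\gamma$.
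As a function of this distance, it is an odd diffeomorphism onto $(-\pi,\pi)$.
By Proposition~\ref{prop:visual}.\eqref{v2}, the line~$L_\gamma$ is therefore a normal graph over the geodesic, with $C^3$ norm~$o(1)$.
This gives~(L1) and the bound on the curvature.
It also shows that, along~$L_\gamma$,
\[
T = v_x(\xi)+o(1) = -v_x(\eta)+o(1),
\]
and that the first two derivatives of $\log |\nabla \rho|$ are~$o(1)$.
By~\eqref{eq:rho} and Proposition~\ref{prop:visual}.\eqref{v3}--\eqref{v4}, we obtain
\[
\pm \frac{(j^\pm)'}{j^\pm} \geq \frac{a^\pm}{2}-o(1) \qquad \text{and} \qquad \frac{(j^\pm)''}{j^\pm} \geq \frac{(a^\pm)^2}{8}-o(1),
\]
where $a^\pm$ are the constants of the two expanding structures.
For large~$R$, this proves~\eqref{eq:convex}.
Since the slope equals $j^+/j^-$, it also proves~(L2).

We now check~(L3).
For fixed $x$ and~$\xi$, the function~$\rho$ is strictly decreasing in~$\eta$ and changes sign.
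Hence $C_x$ is a circle parametrized by~$\xi$.
Its tangent vector is $Z=(-\rho_\eta,\rho_\xi)$, and
\[
\langle Z(\nabla \rho), T \rangle = -\rho_\eta \, \rho_\xi' + \rho_\xi \, \rho_\eta' = |\rho_\xi \rho_\eta| \, \big( \log |\rho_\xi/\rho_\eta| \big)' > 0.
\]
So the direction of~$\nabla \rho$ turns with nonzero speed along~$C_x$, and $T:C_x \to U_x\Hy$ is a local diffeomorphism.
It is uniformly close to the homeomorphism $\gamma \mapsto v_x(\xi)$, so it has degree one and is a diffeomorphism.

Finally, suppose that $\Orb$ is an orbit space.
The group~$\Gamma$ acts freely and cocompactly on $\{|\rho_0| \leq 1\}$, and the interior of this set contains~$I$.
Using a partition of unity on the quotient and convolutions in smooth product charts, approximate~$\rho$ on this set by smooth invariant functions, so that the derivatives in~$x$ of order at most three converge in~$C^1$.
All the properties established above persist for a close enough approximation.
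If the flip is smooth, replace the approximation by its odd part under the flip.
\end{proof}

We can now prove Theorem~\ref{theo:thermostat}.

\begin{proof}[Proof of Theorem~\ref{theo:thermostat}]
Mark the flow, and take a smooth line system~$I$ given by Lemma~\ref{lem:expanding} and Proposition~\ref{prop:lines}.
Under $T:I \to U\Hy$, the motion along the lines at unit speed becomes a $\Gamma$-invariant thermostat $X+\kappa V$ with $|\kappa|<\eps$.

Choose a smooth equivariant map $\Phi_0:I \to \tilde Y$ sending $(\gamma,x)$ into the orbit~$\gamma$.
Such a map is a section of a principal $\R$-bundle over~$I/\Gamma$, so it exists.
By cocompactness, $h(\Phi_0(\gamma,x))$ is based at a bounded distance from~$x$.
By~(L1) and~\eqref{eq:time}, there is~$t_0$ such that $\Phi_0(z_{t_0})$ comes after~$\Phi_0(z)$ on its orbit for every $z \in I$, where $z_t$ denotes the motion along the lines.
Each orbit is an affine line, so we can define
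\[
\Phi(z) = \frac{1}{t_0} \int_0^{t_0} \Phi_0(z_t) \, dt.
\]
This map has positive derivative along the lines, and it covers the identity of~$\Orb$.
It is therefore an equivariant diffeomorphism, and it descends to a smooth orbit equivalence.

A normal variation~$j$ of a curve with geodesic curvature~$\kappa$ changes this curvature by $j''+(\kappa^2-1)j$.
It changes the value of the function~$\kappa$ by $(H\kappa) j+(V\kappa) j'$.
Hence $j^+$ and~$j^-$ solve
\begin{equation} \label{eq:jacobi}
j'' - (V\kappa) \, j' + \mathbb{K} \, j = 0.
\end{equation}
Eliminating $V\kappa$ between the two equations gives
\[
|(j^-)'| \, (j^+)'' + (j^+)' \, (j^-)'' + \mathbb{K} \, \big( |(j^-)'| \, j^+ + (j^+)' \, j^- \big) = 0.
\]
By~\eqref{eq:convex}, it follows that $\mathbb{K}<0$.

Conversely, every thermostat with $\mathbb{K}<0$ is Anosov, by the usual cone argument; compare~\cite{Woj}.
Indeed, by~\eqref{eq:jacobi}, the ratio $q=j'/j$ satisfies $q'=-q^2+(V\kappa) q-\mathbb{K}$.
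For small $\delta>0$, the cone $\delta \leq q \leq 1/\delta$ is strictly invariant in forward time, and $j$ grows exponentially in it.
The cone $\delta \leq -q \leq 1/\delta$ has the same properties in backward time.
The condition $\kappa^2-H\kappa<1$ is convex in~$\kappa$ and holds for $\kappa=0$.
So the thermostats $X+s\kappa V$ are Anosov for $0 \leq s \leq 1$.
Since time changes of Anosov flows are Anosov, the last assertion follows.
\end{proof}

\section{Balanced line systems} \label{sec:balanced}

From now on, $\psi$ is the Reeb flow of~$\alpha$, and it is Anosov and marked.
The form~$\alpha$ is a connection on the principal $\R$-bundle $\tilde Y \to \Orb$.
Its curvature is a $\Gamma$-invariant area form~$\omega$ on~$\Orb$.
For an oriented loop~$C$ in~$\Orb$, the integral of~$\alpha$ over a closed lift of~$C$ does not depend on the lift.
We denote it by $\int_C \alpha$.
It vanishes exactly when the Legendrian lifts of~$C$ are closed.

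\begin{definition}
A smooth line system is \emph{balanced} if $\int_{C_x} \alpha=0$ for every $x \in \Hy$.
\end{definition}

Suppose that $\ell_\psi$ is symmetric.
Apply Theorem~\ref{theo:known}.\eqref{known2} to~$\psi$ and to the reversed flow, marked by~$-h$.
We obtain an equivariant diffeomorphism~$\iota$ of~$\tilde Y$ such that
\begin{equation} \label{eq:iota}
\iota^* \alpha=-\alpha \qquad \text{and} \qquad \iota \text{ induces } \gamma \mapsto \bar\gamma \text{ on } \Orb.
\end{equation}
In particular, the flip is smooth and $\partial^+=\partial^-$.
Proposition~\ref{prop:lines} then provides smooth symmetric line systems.

\begin{proposition} \label{prop:balanced}
There is a balanced line system.
If $\ell_\psi$ is symmetric, every smooth symmetric line system is balanced.
\end{proposition}

\begin{proof}
In a symmetric system, the flip acts on the circle~$C_x$ without fixed points, so it preserves the orientation of~$C_x$.
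By~\eqref{eq:iota}, we get $\int_{C_x} \alpha=-\int_{C_x} \alpha$.
This proves the second assertion.

For the first one, take a smooth line system~$I$, with defining function~$\rho$, whose lines have geodesic curvature $|\kappa|<\frac12$.
The normal exponential map of a line has Jacobian $\cosh r \pm \kappa \sinh r \geq \frac12$ at distance~$r$.
So it pulls back the hyperbolic metric to a complete metric, and it is a diffeomorphism onto~$\Hy$.
Hence the signed distance $\sigma(\gamma,x)$ from~$x$ to~$L_\gamma$, taken positive on the side to which $\nabla \rho$ points, is smooth on $\Orb \times \Hy$.
If $x_0$ is the point of~$L_\gamma$ nearest to~$x$, then
\begin{equation} \label{eq:foot}
d_\gamma \sigma(\gamma,x) = \frac{d_\gamma \rho(\gamma,x_0)}{|\nabla \rho(\gamma,x_0)|}.
\end{equation}

Let $n=\nabla \sigma$.
We claim that
\[
(n,\sigma) : \Orb \times \Hy \to U\Hy \times \R
\]
is a diffeomorphism.
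Indeed, given $(n,r)$, apply the geodesic flow to~$n$ for time~$-r$.
By~(L3), the resulting vector is the positive unit normal of exactly one line.
This defines a smooth inverse.

Thus, for each~$x$, the angle~$\theta$ of~$n$ and the value~$r$ of~$\sigma$ are global coordinates on~$\Orb$.
In these coordinates, write $\omega = f \, dr \wedge d\theta$, where $f$ has constant sign.
Let $C_{x,r}=\{\gamma \mid \sigma(\gamma,x)=r\}$, oriented by~$\theta$, and define
\[
A(x,r) = \int_{C_{x,r}} \alpha.
\]
This function is smooth and $\Gamma$-invariant.
When $x$ moves with velocity~$w$, the loop~$C_{x,r}$ moves with velocity $-\langle n,w \rangle$ in the coordinate~$r$.
By Stokes' formula,
\begin{equation} \label{eq:A}
\partial_r A = \int f \, d\theta \qquad \text{and} \qquad \nabla A = -\int f \, n \, d\theta.
\end{equation}

Both ends of the cylinder~$\Orb$ have infinite area.
To see this, take a small closed disc $B \subseteq \Orb$.
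Take $g \in \Gamma$ whose repelling fixed point lies strictly on the positive side of all the geodesics in~$B$.
Then $\sigma(g^k \gamma,x)=\sigma(\gamma,g^{-k}x) \to +\infty$ uniformly for $\gamma \in B$.
So the end $r>0$ contains infinitely many disjoint discs~$g^kB$, all of the same area.
The other end is treated in the same way.

It follows that $A(x,\cdot)$ is a diffeomorphism of~$\R$.
Let $r(x)$ be its zero.
The function~$r$ is smooth and $\Gamma$-invariant, hence bounded.
By~\eqref{eq:A},
\[
\nabla r = \frac{\int f \, n \, d\theta}{\int f \, d\theta}.
\]
This is an average of all the unit vectors at~$x$ with positive weights.
Therefore $|\nabla r|<1$.

Let $I'$ be the zero set of $\rho'(\gamma,x)=\sigma(\gamma,x)-r(x)$.
Its pencils are the loops $C_{x,r(x)}$, on which $A$ vanishes.
It remains to check that $I'$ is a line system.
Along each geodesic normal to~$L_\gamma$, the function~$\rho'$ has positive derivative and changes sign.
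So the new line is a normal graph over~$L_\gamma$, with uniformly bounded height and derivative by cocompactness.
This gives~(L1).
Since $d_\gamma \rho'=d_\gamma \sigma$, the relation~\eqref{eq:foot} gives~(L2).
Finally, $\nabla \rho'=n-\nabla r$, and $\nabla r$ lies inside the unit circle.
So the direction of~$\nabla \rho'$ is a diffeomorphic function of~$n$, which gives~(L3).
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}

We now turn a balanced line system into a Finsler metric.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $I$ be a balanced line system with defining function~$\rho$.
If $\ell_\psi$ is symmetric, take~$I$ symmetric, with lines of arbitrarily small geodesic curvature.

\medskip

\emph{Step 1. A convex body in each cotangent plane.}
The Legendrian lifts of a pencil~$C_x$ are closed, and the flow permutes them freely and transitively.
As $x$ varies, they form a principal $\R$-bundle over~$M$.
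A section of this bundle gives a smooth equivariant map
\[
\Phi : I \to \tilde Y,
\]
which sends $(\gamma,x)$ into the orbit~$\gamma$, and such that $\Phi^* \alpha$ vanishes on the pencils.
Hence $\Phi^* \alpha$ is given at $(\gamma,x)$ by a covector $p(\gamma,x) \in T_x^*\Hy$.
Its exterior derivative is the pullback of~$\omega$.

Let $Z$ be a nonvanishing vector field tangent to~$C_x$.
The forms $\omega(Z,\cdot)$ and $d_\gamma \rho$ on~$\Orb$ are nonzero and both vanish on~$Z$.
So $\omega(Z,\cdot)=-f_0 \, d_\gamma \rho$ for a nonvanishing function~$f_0$.
On vectors tangent to~$I$, we have $d_\gamma \rho+d_x \rho=0$.
Contracting $d(\Phi^* \alpha)$ with~$Z$, we get
\begin{equation} \label{eq:Zp}
Zp = f_0 \, d_x \rho.
\end{equation}
By~(L3), the velocity of the closed curve $p(\cdot,x)$ thus makes exactly one turn, with nonzero angular speed.
This curve is therefore embedded and positively curved.
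It bounds a convex body $B_x \subseteq T_x^*\Hy$.

By~\eqref{eq:Zp}, the tangent line to~$\partial B_x$ at $p(\gamma,x)$ annihilates $T(\gamma,x)$.
Since $I$ is connected, there is a sign $\epsilon=\pm 1$ such that
\begin{equation} \label{eq:max}
p(\gamma,x)(\epsilon T) = \max_{q \in B_x} q(\epsilon T) \qquad \text{for all } (\gamma,x) \in I.
\end{equation}

\medskip

\emph{Step 2. The action between two points.}
For $y \neq x$, Lemma~\ref{lem:two} gives a unique arc of a line~$L_\gamma$ going from~$y$ to~$x$ with velocity~$\epsilon T$.
Let $D(y,x)$ be the integral of~$\Phi^* \alpha$ along this arc.
It tends to zero as $x \to y$.

When $x$ varies, the arcs sweep out a surface in~$I$ which projects into the curve $C_y \subseteq \Orb$.
So $d(\Phi^* \alpha)$ vanishes on this surface.
Moreover, $\Phi^* \alpha$ vanishes on the pencil over~$y$.
By Stokes' formula,
\begin{equation} \label{eq:dD}
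d_x D(y,x) = p(\gamma,x) \in \partial B_x.
\end{equation}
Integrate the differential of $D(y,\cdot)$ along the arc from~$x$ to~$y$.
By~\eqref{eq:max} and~\eqref{eq:dD}, we obtain
\begin{equation} \label{eq:loop}
D(y,x)+D(x,y) \geq 0.
\end{equation}

On the other hand, $D(y,x)$ is the signed flow time from $\Phi(\gamma,y)$ to $\Phi(\gamma,x)$.
By cocompactness, the images of these points under~$h$ are based at a bounded distance from $y$ and~$x$.
By~(L1) and~\eqref{eq:time}, there are $c,C>0$ such that
\begin{equation} \label{eq:growth}
\epsilon \, D(y,x) \geq c \, d(x,y)-C.
\end{equation}
Comparing with~\eqref{eq:loop} for distant points, we find that $\epsilon=1$.

\medskip

\emph{Step 3. Moving the origin inside.}
We claim that there is a smooth $\Gamma$-invariant function~$u$ such that $du(x)$ lies in the interior of~$B_x$ for every~$x$.
In the language of~\cite{CIPP}, this is a strict subsolution.

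Fix $s>1/c$ and set
\[
u(x) = -\frac1s \log \int_\Hy e^{-s D(y,x)} \, dy.
\]
The integral converges by~\eqref{eq:growth}, and $u$ is $\Gamma$-invariant.
By~\eqref{eq:dD}, the differential $d_x D$ is bounded, and it is continuous off the diagonal.
So $u$ is~$C^1$, and $du(x)$ is the average of the covectors $d_x D(y,x)$ with weights proportional to $e^{-sD(y,x)}$.
These covectors cover~$\partial B_x$, so their average lies in the interior of~$B_x$.
A smooth invariant function $C^1$-close to~$u$ has the same property.
This proves the claim.

If $\ell_\psi$ is symmetric, we choose~$u$ differently.
By~\eqref{eq:iota}, the map $(\gamma,x) \mapsto \iota(\Phi(\bar\gamma,x))$ is also an equivariant Legendrian lift of the pencils.
It is therefore equal to $\psi_{f_1(x)} \circ \Phi$ for a smooth invariant function~$f_1$.
Pulling back~$\alpha$ gives $-p(\bar\gamma,x)=p(\gamma,x)+df_1(x)$.
So $B_x$ is centrally symmetric about $-\frac12 df_1(x)$, and we take $u=-\frac12 f_1$.

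\medskip

\emph{Step 4. The metric.}
Replace~$\Phi$ by $\psi_{-u(x)} \circ \Phi$.
This replaces~$p$ by $p-du$, so the origin now lies in the interior of each~$B_x$.
The support function of~$B_x$ is a $\Gamma$-invariant Finsler metric~$F$.
It is reversible when $\ell_\psi$ is symmetric.

The map~$p$ is a diffeomorphism from~$I$ onto the unit cotangent bundle of~$F$, and it pulls the tautological form back to~$\Phi^* \alpha$.
By~\eqref{eq:max}, the map~$\Phi$ sends each line~$L_\gamma$ into the orbit~$\gamma$ with speed~$F(T)$, which is positive and bounded away from zero.
Since $\Phi$ covers the identity of~$\Orb$, it is a diffeomorphism.
The required diffeomorphism is induced by $\Phi \circ p^{-1}$.

In particular, the geodesics of~$F$ in~$\Hy$ are the lines~$L_\gamma$.
A nontrivial element $g \in \Gamma$ preserves exactly one line which it translates forward, namely the line indexed by its axis.
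So the corresponding class contains exactly one closed geodesic of~$F$, and its length is the period of the corresponding orbit of~$\psi$.
A shortest loop in the class is a closed geodesic.
Hence $\MLS_F=\ell_\psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
The period function is injective by Theorem~\ref{theo:known}.\eqref{known2}, and it takes values in the set of spectra by Theorem~\ref{theo:main}.
Conversely, the geodesic flow of a Finsler metric, when Anosov, has a marking by Theorem~\ref{theo:ghys}.
This marking induces an automorphism of~$\Gamma$.
Every automorphism of~$\Gamma$ is induced by an orbit equivalence of the hyperbolic geodesic flow with itself, so we may assume that the marking induces the identity.
The period function is then the marked length spectrum.

If $\ell_\psi$ is symmetric, Theorem~\ref{theo:main} gives a reversible metric~$F_0$ with Anosov geodesic flow, with spectrum~$\ell_\psi$ and with area $\frac{1}{2\pi} \int_Y |\alpha \wedge d\alpha|$.
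By~\cite[Theorem~1.2]{CS}, every reversible Finsler metric~$F$ with $\MLS_F \geq \MLS_{F_0}$ satisfies $\area(F) \geq \area(F_0)$.
\end{proof}

\section{Geodesic currents with a continuous density} \label{sec:current}

We now prove Theorem~\ref{theo:current}.
For a nontrivial $g \in \Gamma$, let $\Orb_g$ be the set of oriented geodesics having no endpoint fixed by~$g$.
The group $\langle g \rangle$ acts freely and properly on~$\Orb_g$.
We normalize the intersection number by
\[
i(\mu,g) = \tfrac12 \, \mu \big( \{ \gamma \in \Orb_g \mid \gamma \text{ crosses the axis of } g \} / \langle g \rangle \big).
\]

\begin{proof}[Proof of Theorem~\ref{theo:current}]
Give~$\partial$ the $C^1$ structure in which $\nu$ is Lebesgue measure.
Since $\mu$ is invariant, $\nu$ is quasi-invariant.
The Radon--Nikodym derivative~$J$ of an element $g \in \Gamma$ satisfies
\[
J(\xi) J(\eta) = \frac{G(\xi,\eta)}{G(g\xi,g\eta)}
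\]
almost everywhere.
So $J$ agrees almost everywhere with a continuous positive function, and the $C^1$ structure is $\Gamma$-invariant.

Let $S(x,\xi) \subseteq \partial$ be the set of points seen from~$x$ at an angle at least~$\pi/2$ from~$\xi$, and set
\[
\beta(x,\xi) = \Big( \int_{S(x,\xi)} G(\xi,\eta) \, d\nu(\eta) \Big) \, d\nu(\xi).
\]
This length element is continuous and equivariant.
The arc $S(x_t,\xi)$ grows strictly with~$t$, and $\nu$ has full support.
So $\beta(x_1,\xi)/\beta(x,\xi)>1$.
By cocompactness, this ratio is bounded and bounded away from~$1$.
The structure is therefore expanding.

Take a symmetric line system given by Proposition~\ref{prop:lines}.
Using~$\nu$ to compute~$\rho_\eta$, define
\[
F(x,w) = \frac12 \int_{C_x} |d_x \rho(w)| \, \frac{G(\xi,\eta)}{|\rho_\eta|} \, d\nu(\xi).
\]
By~(L3), this is a continuous field of norms.
For a $C^1$ path~$c$, apply the area formula to the projection from $\{(\gamma,t) \mid c(t) \in L_\gamma\}$ to~$\Orb$.
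It gives the Crofton formula
\[
\length_F(c) = \frac12 \int_\Orb \#\{ t \mid c(t) \in L_\gamma \} \, d\mu(\gamma).
\]
In particular, $F$ is $\Gamma$-invariant.

Let $c$ be a $C^1$ loop in the class of~$g$, and let $\tilde c:\R \to \Hy$ be its $g$-invariant lift.
The complement of~$\Orb_g$ is negligible because $\nu$ has no atoms.
Thus
\[
\length_F(c) = \frac12 \int_{\Orb_g/\langle g \rangle} \#\{ t \in \R \mid \tilde c(t) \in L_\gamma \} \, d\mu(\gamma).
\]
If $\gamma$ crosses the axis of~$g$, then $L_\gamma$ separates the two ends of~$\tilde c$.
Hence $\length_F(c) \geq i(\mu,g)$.

Now let $\tilde c$ be the line indexed by the axis of~$g$, and let $\gamma \in \Orb_g$.
By Lemma~\ref{lem:two} and symmetry, $L_\gamma$ meets~$\tilde c$ at most once.
By~(L3), the intersection is transverse.
So $L_\gamma$ meets~$\tilde c$ only if $\gamma$ crosses the axis of~$g$, and then exactly once.
This loop has length~$i(\mu,g)$, which proves that $\MLS_F=i(\mu,\cdot)$.
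\end{proof}

\section{Open questions} \label{sec:open}

The metric in Theorem~\ref{theo:main} is far from unique, since it can be deformed as in~\cite[\S14]{CS}.
We do not know whether such deformations account for all the ambiguity.

\begin{question}
Let $F_0$ and~$F_1$ be reversible Finsler metrics on~$M$ with Anosov geodesic flows and the same marked length spectrum.
Are they joined by a path of Finsler metrics with this spectrum?
\end{question}

The curvature in Theorem~\ref{theo:thermostat} is computed with hyperbolic arclength.
It differs from the flag curvature of the metric in Theorem~\ref{theo:main}, which our construction does not control.

\begin{question}
Is every Anosov Reeb flow on~$UM$ smoothly conjugate to the geodesic flow of a Finsler metric of negative flag curvature?
\end{question}

\end{document}
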